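\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cns}[thm]{Construction}
\newtheorem*{mainthm}{Main Theorem}

\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{Z}_{>0}}
\newcommand{\ocap}{\operatorname{ocap}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\mdim}{\operatorname{mdim}}
\newcommand{\rc}{\operatorname{rc}}

\title{Thin factors and the radius of comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an arbitrary countably infinite amenable group,
acting on a compact metrizable space~$X$.
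We study the action through its thin factors,
that is, the factors generated by functions with small supports.
The results are as follows.
\begin{itemize}
\item
The action has the uniform Rokhlin property if and only if
it has arbitrarily thin factors
on which any given nontrivial group element has few fixed points.
\item
A minimal action with the uniform Rokhlin property
has dynamical comparison.
\item
A free minimal action has both properties,
unless it is an almost one-to-one extension
of an action which is not essentially free.
\item
With the same possible exception,
$\rc (C^* (G, X)) \leq \frac{1}{2} \mdim (X, G)$,
mean dimension zero implies $\mathcal{Z}$-stability,
and the sharp shift embedding theorem holds.
\end{itemize}
\end{abstract}

\maketitle

This paper is about the radius of comparison
of the crossed product by a free minimal action
of a countably infinite amenable group~$G$
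on a compact metrizable space~$X$.
The Phillips--Toms conjecture (Conjecture~6.3.2 of~\cite{Ga})
is the formula
\[
\rc (C^* (G, X)) = \tfrac{1}{2} \mdim (X, G).
\]
The regularity theory of these algebras rests on the inequality $\leq$.
We prove it, with no condition on the growth or structure of~$G$,
for all actions outside one specific class.

Large subalgebras~\cite{Ph1} were designed for this problem.
They have the same radius of comparison as the containing algebra,
and for $G = \Z$ they can be built from Rokhlin towers.
This led to the bound $1 + 36 \mdim (X, \Z)$ in~\cite{Ph2}
and to $\mathcal{Z}$-stability in mean dimension zero~\cite{EN1}.
Niu~\cite{Ni1} isolated two conditions which give the sharp upper bound:
the uniform Rokhlin property,
and Cuntz comparison of open sets.
He verified them for $\Z^d$ in~\cite{Ni2},
and Naryshkin~\cite{Na} verified them for a class of groups
which contains all abelian groups.
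The conjecture for~$\Z$ was recently settled in~\cite{OA};
see~\cite{EN2} for subsequent work.
For general amenable groups,
Glasner and Liu~\cite{GL} proved dynamical comparison
when $X$ is zero dimensional,
and deduced $\mathcal{Z}$-stability when $X$ is finite dimensional.
Their results do not reach positive mean dimension.
To our knowledge,
Niu's two conditions have so far been available
only for special groups or for extensions of special actions.

A factor of a minimal system is \emph{almost one-to-one}
if some fiber of the factor map is a single point.
A subgroup of~$G$ acts \emph{essentially freely} on a $G$-space
if each of its nontrivial elements has a fixed point set
which is null for every $G$-invariant probability measure.

\begin{mainthm}
Let a countably infinite amenable group~$G$ act freely and minimally
on a compact metrizable space~$X$.
Suppose that $G$, or some infinite normal subgroup of~$G$,
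acts essentially freely on every almost one-to-one factor of~$X$.
Then the action has the uniform Rokhlin property
and dynamical comparison.
Moreover:
\begin{enumerate}
\item
$\rc (C^* (G, X)) \leq \frac{1}{2} \mdim (X, G)$.
\item
$C^* (G, X)$ has stable rank one.
\item
If $\mdim (X, G) = 0$,
then $C^* (G, X)$ is $\mathcal{Z}$-stable.
\item
If $m \in \N$ and $\mdim (X, G) < \frac{m}{2}$,
then $X$ embeds equivariantly in the shift on $([0, 1]^m)^G$.
\end{enumerate}
\end{mainthm}

An almost one-to-one factor of a free minimal system has a free orbit,
so it is topologically free.
Minimal topologically free actions which are not essentially free
are called \emph{allosteric};
the first examples for amenable groups are due to Joseph~\cite{Jo}.
Thus a counterexample to any of (1)--(4)
would have to be an almost one-to-one extension of an allosteric action.
For every~$G$,
the hypothesis holds if all ergodic measures are mixing,
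if all infinite subgroups act minimally,
or if there is a free distal factor.
For many groups it holds for all free minimal actions.
See Proposition~\ref{P_Ex}.

We do not prove the full conjecture.
The lower bound for the radius of comparison is not considered here,
and we do not know whether the hypothesis on factors can be dropped.
Theorem~\ref{T_URP},
which characterizes the uniform Rokhlin property
for arbitrary actions of~$G$,
identifies the statement that our method would need.

Here is the difficulty, and the way around it.
In dimension zero,
towers and matchings are produced by local algorithms.
In positive dimension the input sets have boundaries,
and an algorithm spreads them over a region of uncontrolled size.
In a thin factor,
the boundaries of any finite family of sets
can be made small \emph{in total} (Lemma~\ref{L_Wall}).
We give two procedures whose total loss stays bounded
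however many steps they take.
The first reduces the number of colors in a proper coloring.
It combines Linial's color reduction~\cite{Li}
with a summable sequence of discarded sets.
The second repeatedly halves a subequivalence.
It is modeled on the implication $3 a \leq 2 b \Rightarrow a \leq b$
of Glasner and Liu (Theorem~B of~\cite{GL}),
and on degree splitting in distributed computing~\cite{GS}.
A potential function keeps the boundaries from spreading.

Section~\ref{Sec_Pre} contains preliminaries.
Section~\ref{Sec_Thin} introduces thin factors
and relates them to almost one-to-one factors.
Color reduction is in Section~\ref{Sec_Col},
and the characterization of the uniform Rokhlin property
is in Section~\ref{Sec_URP}.
Section~\ref{Sec_Cmp} treats comparison inside a thin factor.
In Section~\ref{Sec_Main} we prove the Main Theorem and give examples.

\section{Capacity and subequivalence}\label{Sec_Pre}

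Throughout, $G$ is a countably infinite amenable group
and $X$ is a nonempty compact metrizable $G$-space.
We write $M (X)$ for the set of invariant Borel probability measures,
and put $\ocap (A) = \sup_{\mu \in M (X)} \mu (A)$
for a Borel set $A \subset X$.
For closed sets this is the usual orbit capacity.
Invariant measures on a factor lift to~$X$,
so a set in a factor has the same capacity as its preimage.
A nonempty finite set $S \subset G$ is \emph{$(K, \ep)$-invariant}
if $| k S \triangle S | < \ep | S |$ for all $k \in K$.
Sufficiently invariant sets are arbitrarily large.

The first lemma is standard.

\begin{lem}\label{L_Usc}
Let $u, u_1, u_2, \ldots$
be bounded upper semicontinuous functions on~$X$.
\begin{enumerate}
\item\label{L_Usc_1}
If $u_n$ decreases pointwise to~$u$,
then $\sup_{\mu \in M (X)} \int u_n \, d \mu$
decreases to $\sup_{\mu \in M (X)} \int u \, d \mu$.
\item\label{L_Usc_2}
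If $\int u \, d \mu < 0$ for all $\mu \in M (X)$,
then $\sum_{s \in S} u (s x) < 0$
for all sufficiently invariant~$S$ and all $x \in X$.
\end{enumerate}
\end{lem}

\begin{proof}
Integration of such a function is upper semicontinuous
on the compact space of probability measures.
For~(\ref{L_Usc_1}),
intersect the decreasing compact sets
$\{ \mu \in M (X) \colon \int u_n \, d \mu \geq c \}$.
If (\ref{L_Usc_2}) failed,
a cluster point of measures $| S |^{-1} \sum_{s \in S} \delta_{s x}$
would be an invariant measure with $\int u \, d \mu \geq 0$.
\end{proof}

In particular,
a closed set of capacity less than~$\eta$
has a neighborhood of capacity less than~$\eta$.

We use subsets of $X \times \N$
which meet only finitely many of the \emph{sheets} $X \times \{ i \}$.
A subset of~$X$ is regarded as lying in one sheet.
We write $A + B$ for the disjoint union,
placed on separate sheets,
and $n A$ for the sum of $n$ copies of~$A$.
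A \emph{move} is a map $(x, i) \mapsto (g x, j)$
from one sheet to another, with $g \in G$.

\begin{dfn}[cf.~\cite{Ke}]\label{D_Sub}
Let $A$ be compact and let $B$ be open.
We write $A \prec B$ if $A$ is a finite union of compact sets~$A_l$,
each in one sheet,
and there are moves $\tau_l$
such that the sets $\tau_l A_l$ are disjoint subsets of~$B$.
If $A$ is open,
$A \prec B$ means that this holds for every compact subset of~$A$.
The action has \emph{(dynamical) comparison} if $A \prec B$
whenever $A \subset X$ is closed, $B \subset X$ is open,
and $\mu (A) < \mu (B)$ for all $\mu \in M (X)$.
\end{dfn}

The sets $A_l$ can be enlarged to open sets with the same properties.
So if $A$ is compact and $A \prec B$,
then the same holds for some compact neighborhood of~$A$.
The relation is transitive, respects sums,
and passes to preimages under factor maps.
If $A \prec B$ and $A' \prec B'$, then $A \cup A' \prec B + B'$.

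The next lemma is surely known.
Its proof moves no point of~$X$.

\begin{lem}\label{L_Count}
Let $A_1, \ldots, A_m \subset X$ be closed,
let $B_1, \ldots, B_n \subset X$ be open,
and suppose that $\sum_i 1_{A_i} \leq \sum_j 1_{B_j}$.
Then $A_1 + \cdots + A_m \prec B_1 + \cdots + B_n$.
\end{lem}

\begin{proof}
Use induction on~$m$, the case $m = 0$ being trivial.
By compactness and semicontinuity,
there are open sets $B_j'$ with $\overline{B_j'} \subset B_j$
for which the hypothesis still holds.
Choose continuous functions $f_j \colon X \to [0, 1]$
which are $1$ on $B_j'$ and $0$ off~$B_j$.
The closed sets
\[
D_j = \big\{ x \in A_1 \colon f_j (x) \geq \tfrac{1}{2}
   \text{ and } f_i (x) \leq \tfrac{1}{2} \text{ for all } i < j \big\}
 \subset B_j
\]
cover~$A_1$.
If $x \in D_i \cap D_j$ with $i < j$,
then $f_i (x) = \frac{1}{2}$, so $x \notin B_i'$.
Hence the sets $D_j \cap B_j'$ are disjoint subsets of~$A_1$,
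and $\sum_{i \geq 2} 1_{A_i} \leq \sum_j 1_{B_j' \setminus D_j}$.
Send $D_j$ to the sheet of~$B_j$,
and apply the induction hypothesis to the remaining sets.
\end{proof}

\begin{cor}\label{C_Mult}
Let $A \subset X$ be closed and let $B \subset X$ be open,
with $\mu (A) < \mu (B)$ for all $\mu \in M (X)$.
Then $q A \prec q B$ for some $q \in \N$.
\end{cor}

\begin{proof}
Lemma \ref{L_Usc}(\ref{L_Usc_2}) gives $S$ with
$\sum_{s \in S} 1_{s^{-1} A} \leq \sum_{s \in S} 1_{s^{-1} B}$.
Apply Lemma~\ref{L_Count}, and take $q = | S |$.
\end{proof}

\section{Thin factors}\label{Sec_Thin}

In this section we define thin factors,
prove the general position lemma which makes them useful,
and give conditions under which they are nearly free.

\begin{dfn}\label{D_Fac}
Let $\Phi = (\ph_i)_{i \in I}$ be a countable family
of continuous functions $X \to [0, 1]$.
The factor $X_{\Phi}$ \emph{generated by}~$\Phi$ is the image of
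$x \mapsto (\ph_i (g x))_{i \in I, \, g \in G}$.
We regard each $\ph_i$ as a function on $X_{\Phi}$ as well.
For $k \in G$, let
\[
\Fix_{\Phi} (k) = \big\{ x \in X \colon \ph_i (g k x) = \ph_i (g x)
  \text{ for all } i \in I \text{ and } g \in G \big\}
\]
be the preimage of the fixed point set of $k$ in~$X_{\Phi}$.
When $I$ is finite, put
\[
T_{\Phi} = \sum_{i \in I} \{ \ph_i > 0 \}
\qquad \text{and} \qquad
w (\Phi) = \sup_{\mu \in M (X)} \sum_{i \in I} \mu ( \{ \ph_i > 0 \} ).
\]
\end{dfn}

Informally, $X_{\Phi}$ is thin if $w (\Phi)$ is small.
The point of the following lemma
is that the bound does not depend on~$n$.
It is a dynamical form of Lebesgue's covering by staggered bricks.
Covers with small average overlap
also underlie the dimension studied in~\cite{Me}.

\begin{lem}\label{L_Wall}
Let $\Phi$ be finite.
For $j = 1, \ldots, n$, let $C_j \subset O_j \subset X_{\Phi}$,
with $C_j$ closed and $O_j$ open.
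Then there are open sets $P_j$ such that
$C_j \subset P_j \subset \overline{P_j} \subset O_j$ and
\[
\partial P_1 + \cdots + \partial P_n \prec T_{\Phi}.
\]
In particular, $\sum_j \mu (\partial P_j) \leq w (\Phi)$
for all $\mu \in M (X_{\Phi})$.
\end{lem}

\begin{proof}
Call a finite intersection of sets of the form
$\{ y \colon \ph_i (g y) > t \}$ or $\{ y \colon \ph_i (g y) < t \}$,
with $0 < t < 1$, a \emph{box}.
Boxes form a base for the topology.
Cover each $C_j$ by finitely many boxes
which remain inside $O_j$ when their inequalities are made nonstrict.
By compactness, all of these boxes may be enlarged slightly.
So we may assume that no number~$t$ occurs
in two of the inequalities used,
over all boxes and all~$j$.

Let $P_j$ be the union of the boxes chosen for~$C_j$.
Its boundary is covered by the closed sets
$\{ y \colon \ph_i (g y) = t \}$
which come from its own inequalities.
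Move such a set by~$g$ into the sheet of $\{ \ph_i > 0 \}$.
Its image is $\{ \ph_i = t \}$.
These images are disjoint, since the numbers~$t$ are distinct.
\end{proof}

\begin{dfn}\label{D_Thin}
An element $k \in G$ is \emph{thinly free} on~$X$
if for every $\delta > 0$ there is a finite family $\Phi$ such that
$w (\Phi) < \delta$ and $\ocap (\Fix_{\Phi} (k)) < \delta$.
\end{dfn}

The function $w$ is subadditive,
and enlarging $\Phi$ shrinks $\Fix_{\Phi} (k)$.
So finitely many thinly free elements
can always be handled by one family.

\begin{lem}\label{L_Alm}
Let $X$ be infinite and minimal, and let $k \in G$.
Suppose that in every almost one-to-one factor of~$X$,
the fixed point set of~$k$ has capacity zero.
Then $k$ is thinly free.
\end{lem}

\begin{proof}
Let $\delta > 0$ and fix $x_0 \in X$.
All orbits are infinite, so $\ocap (\{ x_0 \}) = 0$.
Choose open sets $U_1, U_2, \ldots$ with intersection $\{ x_0 \}$
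and with $\ocap (U_j) < 2^{-j-1} \delta$.
Choose $\ph_j \colon X \to [0, 1]$ continuous,
zero off~$U_j$, and with $\ph_j (x_0) = 1$.
Put $\Psi = (\ph_j)_{j \in \N}$.
The fiber of $X \to X_{\Psi}$ through $x_0$ is $\{ x_0 \}$,
so $\ocap (\Fix_{\Psi} (k)) = 0$.
For $\Phi_r = (\ph_1, \ldots, \ph_r)$ we have $w (\Phi_r) < \delta$,
and the closed sets $\Fix_{\Phi_r} (k)$ decrease to $\Fix_{\Psi} (k)$.
Apply Lemma \ref{L_Usc}(\ref{L_Usc_1}).
\end{proof}

The rest of this section is needed only for the passage
from a normal subgroup to the whole group.

\begin{lem}\label{L_Sec}
Let $X$ be free and minimal.
Let $N$ be an infinite normal subgroup of~$G$,
let $C \subset N$ be a subgroup of finite index, and let $\delta > 0$.
Then there is an open set $W \subset X$ with $\ocap (W) < \delta$
which meets every $C$-orbit.
\end{lem}

\begin{proof}
Choose $m \in \N$ with $m > 2 / \delta$,
a set $E \subset N$ with $m [N : C]$ elements,
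and $x_0 \in X$.
Choose $\ph \colon X \to [0, 1]$ continuous
with $\ph (x_0) = 1$ and $\ocap (\{ \ph > 0 \}) < \delta / 2$,
and such that $\ph (e^{-1} f x_0) = 0$ for distinct $e, f \in E$.
Let $Y$ be the factor generated by~$\ph$.
The points of $E x_0$ have distinct images in~$Y$.
Since $N$ is normal,
the points of $Y$ whose $N$-orbit has at least $| E |$ elements
form an open $G$-invariant set.
By minimality it is all of~$Y$.
The same count shows that every $C$-orbit in~$Y$
has at least $m$ elements:
apply it to $N y = \bigcup_a a C y$,
with $a$ running through coset representatives.

By compactness and Lemma~\ref{L_Wall},
there are open sets $P_1, \ldots, P_n$ covering~$Y$,
with $\sum_j \mu (\partial P_j) \leq \ocap (\{ \ph > 0 \})$
for all $\mu \in M (Y)$,
and sets $F_j \subset C$ with $m$ elements,
such that for each~$j$ the sets $f P_j$, $f \in F_j$, are disjoint.
Put $F = \bigcup_j F_j$ and $Q_j = F^{-1} F \bigcup_{i < j} P_i$.
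The closed set
$W_0 = \bigcup_j \big( \overline{P_j} \setminus Q_j \big)$
meets every $C$-orbit,
as one sees by taking the least $j$ for which the orbit meets~$P_j$.
The sets $f (P_j \setminus Q_j)$,
for $j = 1, \ldots, n$ and $f \in F_j$, are disjoint.
So $\ocap (W_0) \leq \frac{1}{m} + \ocap (\{ \ph > 0 \}) < \delta$.
Let $W$ be the preimage of a small neighborhood of~$W_0$.
\end{proof}

\begin{prp}\label{P_Nor}
Let $X$ be free and minimal,
and let $N$ be an infinite normal subgroup of~$G$.
\begin{enumerate}
\item\label{P_Nor_1}
If $k \neq 1$ commutes with a finite index subgroup of~$N$,
then $k$ is thinly free.
\item\label{P_Nor_2}
If all elements of $N \setminus \{ 1 \}$ are thinly free,
then so are all elements of $G \setminus \{ 1 \}$.
\end{enumerate}
\end{prp}

\begin{proof}
Let $\delta > 0$.

For~(\ref{P_Nor_1}), let $C$ be the centralizer of $k$ in~$N$.
By freeness and compactness,
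there are continuous functions $\psi_1, \ldots, \psi_d \colon X \to [0, 1]$
which together separate $x$ from $k x$ for every $x \in X$.
Take $W$ as in Lemma~\ref{L_Sec},
with $\ocap (W) < \delta / (d + 1)$.
Choose $\chi \colon X \to [0, 1]$ continuous with $\{ \chi > 0 \} = W$,
and put $\Phi = (\chi, \chi \psi_1, \ldots, \chi \psi_d)$.
Then $w (\Phi) < \delta$.
Suppose $x \in \Fix_{\Phi} (k)$,
and choose $c \in C$ with $c x \in W$.
Then $\chi (c k x) = \chi (c x) > 0$,
so $\psi_i (c x) = \psi_i (c k x) = \psi_i (k c x)$ for all~$i$.
This is impossible, so $\Fix_{\Phi} (k) = \varnothing$.

For~(\ref{P_Nor_2}), let $k \in G \setminus \{ 1 \}$.
By~(\ref{P_Nor_1}),
we may assume that $k$ has infinitely many conjugates under~$N$.
Choose $m > 2 / \delta$ of them, say $k_1, \ldots, k_m$.
For $i \neq j$ we have $k_i^{-1} k_j \in N \setminus \{ 1 \}$.
So there is $\Phi$ with $w (\Phi) < \delta$
and $\ocap ( \Fix_{\Phi} (k_i^{-1} k_j) ) < m^{-2}$
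whenever $i \neq j$.
The sets $\Fix_{\Phi} (k_i)$ are translates of $\Fix_{\Phi} (k)$,
and
$\Fix_{\Phi} (k_i) \cap \Fix_{\Phi} (k_j)
  \subset \Fix_{\Phi} (k_i^{-1} k_j)$.
Therefore $m \, \mu (\Fix_{\Phi} (k)) \leq 2$ for all $\mu \in M (X)$.
\end{proof}

\section{Reducing the number of colors}\label{Sec_Col}

Let $K \subset G \setminus \{ 1 \}$ be finite, nonempty, and symmetric.
A set $U$ is \emph{$K$-separated} if $K U \cap U = \varnothing$.
A closed set containing no fixed point of any element of~$K$
is covered by finitely many open $K$-separated sets,
which we think of as colors.
Compactness gives no bound on their number.
We show that, after discarding a small set,
there is a bound which does not depend on the factor.

The combinatorial ingredient in the following lemma
is the family of graphs of polynomials,
used as in~\cite{EFF} and~\cite{Li}.

\begin{lem}\label{L_Step}
Let $\Phi$ be finite, with $w (\Phi) \leq 1$.
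Let $Z \subset X_{\Phi}$ be a closed set which is covered by
$n \geq 2$ open $K$-separated sets,
and put $t = \lceil \log_2 n \rceil$.
Then there is a closed set $Z' \subset Z$
with $\ocap (Z \setminus Z') \leq 4 | K | / t$
which is covered by $4 t^4$ open $K$-separated sets.
\end{lem}

\begin{proof}
Let $O_1, \ldots, O_n$ be the given sets.
Shrink them to a closed cover of~$Z$,
and apply Lemma~\ref{L_Wall} to get $P_1, \ldots, P_n$.
The closed sets $C_i = \overline{P_i} \setminus \bigcup_{j < i} P_j$
cover~$Z$,
and $\sum_i \mu (C_i) \leq 1 + w (\Phi) \leq 2$
for every invariant measure~$\mu$.
By Lemma \ref{L_Usc}(\ref{L_Usc_1}),
there are closed neighborhoods $D_i \subset O_i$ of the sets $C_i$
such that $\sum_i \mu (D_i) \leq 3$ for every~$\mu$.
The function
\[
m (y) = \sum_{k \in K} \sum_{i = 1}^n 1_{D_i} (k y)
\]
is upper semicontinuous and integer valued,
with $\int m \, d \mu \leq 3 | K |$.
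So $\{ m > t \}$ is closed and has capacity at most $3 | K | / t$.
Remove from $Z$ an open neighborhood of this set
with capacity less than $4 | K | / t$,
and call the result~$Z'$.

Choose a prime $q$ with $t^2 < q \leq 2 t^2$.
Since $q^t \geq n$,
there are $n$ distinct polynomials of degree less than~$t$
over~$\mathbb{F}_q$.
Let $\Lambda_1, \ldots, \Lambda_n \subset \mathbb{F}_q^2$
be their graphs.
Each has $q$ points, and any two share fewer than $t$ points.
So none of them is covered by $t$ or fewer of the others.
For $c \in \mathbb{F}_q^2$, define
\[
E_c = \bigcup \{ D_i \colon c \in \Lambda_i \}
\qquad \text{and} \qquad
U_c = \operatorname{int} (E_c) \setminus K E_c.
\]
These are at most $4 t^4$ open $K$-separated sets~$U_c$.

Let $y \in Z'$, and choose $i$ with $y \in C_i$.
The set $J = \{ j \colon K y \cap D_j \neq \varnothing \}$
has at most $m (y) \leq t$ elements.
It does not contain~$i$, because $D_i$ is $K$-separated.
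Choose $c \in \Lambda_i \setminus \bigcup_{j \in J} \Lambda_j$.
Then $y \in \operatorname{int} (E_c)$
and $K y \cap E_c = \varnothing$, so $y \in U_c$.
\end{proof}

\begin{prp}\label{P_Col}
For every $K$ as above and every $\eta > 0$,
there is $n_0 \in \N$ with the following property.
Let $\Phi$ be any finite family with $w (\Phi) \leq 1$,
and let $Z \subset X_{\Phi}$ be a closed set
containing no fixed point of any element of~$K$.
Then there is a closed set $Z' \subset Z$
with $\ocap (Z \setminus Z') \leq \eta$
which is covered by $n_0$ open $K$-separated sets.
\end{prp}

\begin{proof}
Choose $n_0 \geq 2^{64}$ with $8 | K | / \log_2 n_0 \leq \eta$.
Start with any finite cover of $Z$ by open $K$-separated sets,
and apply Lemma~\ref{L_Step}
as long as the number of sets exceeds~$n_0$.
For $t \geq 64$ we have $\lceil \log_2 (4 t^4) \rceil \leq t / 2$.
So the successive values of~$t$ decrease by a factor of at least~$2$,
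and the process stops.
All values used exceed $\log_2 n_0$.
The total capacity discarded is thus at most
$4 | K | \sum t^{-1} \leq 8 | K | / \log_2 n_0$.
\end{proof}

\section{The uniform Rokhlin property}\label{Sec_URP}

A \emph{castle} is a finite family of pairs $(S_i, V_i)$,
with $S_i \subset G$ finite and nonempty and $V_i \subset X$,
such that the \emph{levels} $s V_i$, for all $i$ and all $s \in S_i$,
are disjoint.
The $S_i$ are its \emph{shapes}, the $V_i$ are its \emph{bases},
and $X \setminus \bigcup_i S_i V_i$ is its \emph{remainder}.
It is \emph{open} if its bases are open.

\begin{dfn}[\cite{Ni1}]\label{D_URP}
The action has the \emph{uniform Rokhlin property}
if for every finite $K_0 \subset G$ and every $\ep > 0$
there is an open castle whose shapes are $(K_0, \ep)$-invariant
and whose remainder has capacity less than~$\ep$.
\end{dfn}

By Lemma \ref{L_Usc}(\ref{L_Usc_1}),
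the bases can be shrunk so that the levels have disjoint closures.

\begin{thm}\label{T_URP}
An action of~$G$ on a compact metrizable space~$X$
has the uniform Rokhlin property
if and only if every element of $G \setminus \{ 1 \}$ is thinly free.
\end{thm}

To construct castles we run the algorithm
of Ornstein and Weiss~\cite{OW}, one color at a time,
as in~\cite{KS}.
Proposition~\ref{P_Col} fixes the number of steps
before the factor is chosen.

\begin{proof}[Proof of Theorem~\ref{T_URP}]
Assume the uniform Rokhlin property.
Let $k \neq 1$ and $\ep > 0$.
Choose an open castle whose shapes are $(\{ k \}, \ep)$-invariant
and have more than $1 / \ep$ elements,
and whose remainder has capacity less than~$\ep$.
Choose $\Phi = (\ph_i)$ with $\{ \ph_i > 0 \} = V_i$.
Then $w (\Phi) < \ep$.
If $x \in s V_i \cap \Fix_{\Phi} (k)$ with $s \in S_i$,
then $k x \in s V_i \cap k s V_i$, so $k s \notin S_i$.
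Hence $\ocap (\Fix_{\Phi} (k)) \leq 2 \ep$.
Thus $k$ is thinly free.

For the converse, let $K_0$ and $\ep$ be given.
Choose $\gamma \in (0, \frac{1}{2})$ with $5 \gamma < \ep$,
so small that whenever $F$ is $(K_0, \gamma)$-invariant
and $S \subset F$ has more than $(1 - \gamma) | F |$ elements,
then $S$ is $(K_0, \ep)$-invariant.
Choose $n$ with $(1 - \gamma)^n < \gamma$.
Choose successively $(K_0, \gamma)$-invariant sets $F_1, \ldots, F_n$,
each with at least two elements, such that
\begin{equation}\label{Eq_Fol}
| F_j^{-1} F_i \setminus F_i | \leq \tfrac{1}{2} \gamma | F_i |
\qquad \text{for } j < i.
\end{equation}
Put $F = \bigcup_j F_j$ and $K = F^{-1} F \setminus \{ 1 \}$.
Let $n_0$ be as in Proposition~\ref{P_Col} with $\eta = \gamma$,
and put $L = (F^{-1} F)^{n n_0}$.
Only now choose $\Phi$, such that
\[
| F | \cdot | L | \cdot w (\Phi) < \gamma
\qquad \text{and} \qquad
\ocap \Big( \bigcup\nolimits_{k \in K} \Fix_{\Phi} (k) \Big) < \gamma.
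\]
It suffices to find the castle in $Y = X_{\Phi}$.

Remove from $Y$ an open neighborhood, of capacity less than~$\gamma$,
of the fixed points of the elements of~$K$.
Apply Proposition~\ref{P_Col} to what is left,
and then Lemma~\ref{L_Wall}.
We get open $K$-separated sets $U_1, \ldots, U_{n_0}$,
with union $U$, such that for all $\mu \in M (Y)$ we have
\[
\mu (U) \geq 1 - 2 \gamma
\qquad \text{and} \qquad
\sum_c \mu (\partial U_c) \leq w (\Phi).
\]

Start with $A = \varnothing$.
For $j = n, n - 1, \ldots, 1$,
and for each $j$ for $c = 1, \ldots, n_0$, do the following.
Using the current set~$A$, define
\[
S (y) = \{ f \in F_j \colon f y \notin A \}
\qquad \text{and} \qquad
Y_{j, c} = \{ y \in U_c \colon | S (y) | > (1 - \gamma) | F_j | \}.
\]
For each $S \subset F_j$ with $| S | > (1 - \gamma) | F_j |$,
record the pair with shape $S$
and base $\{ y \in Y_{j, c} \colon S (y) = S \}$.
Then replace $A$ by $A \cup F_j Y_{j, c}$.
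The sets $f U_c$, $f \in F_j$, are disjoint.
So the recorded pairs form a Borel castle
with $(K_0, \ep)$-invariant shapes,
and at every stage the union of its levels is~$A$.

Fix $\mu \in M (Y)$.
Disjointness of the levels gives
\begin{equation}\label{Eq_Cen}
\sum_{i, c} | F_i | \, \mu (Y_{i, c}) \leq (1 - \gamma)^{-1} \leq 2.
\end{equation}
Let $A_j$ be the set $A$ after $F_j$ has been used with all colors,
and put $A_{n + 1} = \varnothing$.
Since $A_{j + 1} = \bigcup_{i > j} \bigcup_c F_i Y_{i, c}$,
it follows from (\ref{Eq_Fol}) and~(\ref{Eq_Cen}) that
$\mu (F_j^{-1} A_{j + 1}) \leq \mu (A_{j + 1}) + \gamma$.
For every $y \in U$,
at least $\gamma | F_j |$ elements $f \in F_j$ satisfy $f y \in A_j$:
either $y$ was rejected for this reason,
or all of $F_j y$ was added.
If $y \notin F_j^{-1} A_{j + 1}$,
none of these points is in $A_{j + 1}$.
Integrating over~$y$, we get
\[
\mu (A_j \setminus A_{j + 1})
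 \geq \gamma \, \mu \big( U \setminus F_j^{-1} A_{j + 1} \big)
 \geq \gamma \big( 1 - \mu (A_{j + 1}) - 3 \gamma \big).
\]
By induction,
$1 - \mu (A_1) \leq (1 - \gamma)^n + 3 \gamma \leq 4 \gamma$.

There were $n n_0$ steps,
so every base is a Boolean combination
of the sets $g U_c$ with $g \in L$.
Its boundary therefore lies in the closed set
$W = L \bigcup_c \partial U_c$.
Removing $W$ from all bases gives an open castle.
Its remainder is contained in $(Y \setminus A_1) \cup F W$,
which has capacity at most
$4 \gamma + | F | \cdot | L | \cdot w (\Phi) < \ep$.
\end{proof}

\section{Comparison in a thin factor}\label{Sec_Cmp}

In this section $\Phi$ is a fixed finite family,
$Y = X_{\Phi}$, and $T = T_{\Phi}$.
All sets lie in $Y \times \N$.
No freeness or minimality is assumed.
The goal is Proposition~\ref{P_Cmp},
a comparison theorem in which the error
is an absolute constant times~$T$.

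A subequivalence $d A \prec 2 B$ determines a graph
in which the points of $A$ are vertices of degree~$d$
and the points of $B$ are edges.
To get $A \prec B$, each vertex must be given an edge of its own.

\begin{cns}\label{Cn_Gr}
Let $d \in \{ 2, 3 \}$, let $A$ be compact, let $B$ be open,
and suppose that $d A \prec 2 B = B \times \{ 1, 2 \}$.
For $c = 1, \ldots, d$,
there are a finite open cover $(O_{c, l})_l$ of~$A$ and moves $\tau_{c, l}$
such that all the sets $\tau_{c, l} O_{c, l}$
are disjoint subsets of $B \times \{ 1, 2 \}$.
By Lemma~\ref{L_Wall},
we can shrink these covers to open covers $(P_{c, l})_l$ of~$A$
such that $W = \bigcup_{c, l} \partial P_{c, l}$ satisfies $W \prec T$.
Put
\[
\Omega = \Big( \bigcap\nolimits_c \bigcup\nolimits_l P_{c, l} \Big)
  \setminus W.
\]
Then $\Omega$ is open, $\partial \Omega \subset W$,
and $A \subset \Omega \cup W$.
For $v \in \Omega$,
let $l (v, c)$ be the least $l$ with $v \in P_{c, l}$.
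It is locally constant in~$v$.
The map $\theta (v, c) = \tau_{c, l (v, c)} (v)$
from $\Omega \times \{ 1, \ldots, d \}$ to $B \times \{ 1, 2 \}$
is injective and open.

The \emph{vertices} of the graph are the points of~$\Omega$.
The pairs $(v, c)$ are the \emph{half edges} at~$v$,
and $(c, l (v, c))$ is the \emph{label} of $(v, c)$.
If $\theta (v, c) = (b, e)$,
we call $e$ the \emph{side} of $(v, c)$,
and put $\overline{\theta} (v, c) = (b, 3 - e)$.
If $\overline{\theta} (v, c) = \theta (v', c')$,
then $(v, c)$ and $(v', c')$ form an \emph{edge}.
If there is no such pair, then $(v, c)$ is \emph{loose}.
Loops and multiple edges are allowed.

All walks are understood to be nonbacktracking.
The \emph{letter} of a step is the ordered pair of labels
of the two half edges it crosses,
and the \emph{word} of a walk is its sequence of letters.
A letter determines the sides, the sheets,
and the move which carries the initial vertex to the terminal one.
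So the word of a walk $p$ determines an element $\gamma (p) \in G$,
the product of the group elements of these moves.
No letter equals its reverse,
since the two halves of an edge have different sides.

A vertex is \emph{$R$-complete}
if no vertex within distance~$R$ of it has a loose half edge.
All points near an $R$-complete vertex $v$ are $R$-complete vertices,
and the walks of length at most~$R$ starting at them
have the same words as those starting at~$v$.
A \emph{rule of radius~$R$} assigns to each $R$-complete vertex
one of its half edges, or nothing.
We require that the assignment depend only on these words,
and that the two halves of an edge never both be assigned.
Vertices which get nothing are \emph{exceptional}.
\end{cns}

A rule cannot be used near~$W$,
and the neighborhood in which it fails may be very much larger than~$W$.
The next lemma shows that this costs nothing.
Vertices in that neighborhood can take the edge which points towards~$W$.

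\begin{lem}\label{L_Glue}
In Construction~\ref{Cn_Gr}, suppose a rule of radius~$R$ is given.
Then $A \subset A' \cup A''$,
where $A'$ is a compact set of exceptional $R$-complete vertices,
$A''$ is compact, and $A'' \prec B + T$.
\end{lem}

\begin{proof}
Choose a continuous function $\sigma \colon Y \times \N \to [0, 1]$
which is $1$ on~$W$ and has compact support with $\supp (\sigma) \prec T$.

Let $u \colon \overline{\Omega} \to [0, 1]$ be continuous
and equal to $1$ on $\partial \Omega$.
Define $\widetilde{u}$ on $B \times \{ 1, 2 \}$
by $\widetilde{u} (\theta (v, c)) = u (v)$,
and $\widetilde{u} = 1$ off the range of~$\theta$.
This function is continuous.
Indeed, if $\theta (v_n, c_n)$ converges to a point outside the range,
then all cluster points of $(v_n)$ lie in $\partial \Omega$.
Define
\[
(\mathcal{L} u) (v)
 = \max \Big( \sigma (v), \,
    \tfrac{1}{2} \max_c \widetilde{u} \big( \overline{\theta} (v, c) \big)
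     \Big)
\]
for $v \in \Omega$, and $\mathcal{L} u = 1$ on $\partial \Omega$.
Then $\mathcal{L}$ is a strict contraction
on the complete metric space of such functions~$u$.
Let $h$ be its fixed point.

We have $h (v) \geq \frac{1}{2} h (v')$ for adjacent vertices,
and $h (v) \geq \frac{1}{2}$ if $v$ has a loose half edge.
So, with $t = 2^{- R - 2}$,
the compact set $\Omega_0 = \{ h \leq t \} \subset \Omega$
consists of $R$-complete vertices.
The rule is locally constant on it.
Let $A'$ be the compact set of exceptional vertices in~$\Omega_0$.

Call a half edge $(v, c)$ \emph{selected} in either of two cases:
\begin{enumerate}
\item\label{Gl_1}
$v \in \Omega_0$ and the rule assigns $(v, c)$ to~$v$.
\item\label{Gl_2}
$\sigma (v) = 0$, $h (v) \geq t$,
and $\widetilde{h} \big( \overline{\theta} (v, c) \big) = 2 h (v)$.
\end{enumerate}
The set of selected half edges is compact,
since $\{ v \in \overline{\Omega} \colon \sigma (v) = 0 \}$
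is a compact subset of~$\Omega$.
Because $\mathcal{L} h = h$,
every point of $A \setminus (A' \cup \supp (\sigma))$
has a selected half edge.

The two halves of an edge, at $v$ and~$v'$, are never both selected.
They cannot both be of type~(\ref{Gl_1}).
If the one at $v$ is of type~(\ref{Gl_2}),
then $h (v') = 2 h (v) > t$.
So $v' \notin \Omega_0$, and $h (v) \neq 2 h (v')$,
and the half at $v'$ is of neither type.

For each label $(c, l)$,
let $D_{c, l}$ be the compact set of vertices
which have a selected half edge with this label.
Map $D_{c, l}$ into $B$ by applying $\tau_{c, l}$ and forgetting the side.
By the previous paragraph, the images are disjoint.
Take $A'' = \supp (\sigma) \cup \bigcup_{c, l} D_{c, l}$.
\end{proof}

The following lemma is a version, with an error term,
of Theorem~B of~\cite{GL}.
The use of amenability to orient a tree goes back to~\cite{Ad}.

\begin{lem}\label{L_Three}
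If $A$ is compact, $B$ is open, and $3 A \prec 2 B$,
then $A \prec B + T$.
\end{lem}

\begin{proof}
Use Construction~\ref{Cn_Gr} with $d = 3$.
By Lemma~\ref{L_Glue},
it suffices to find a rule with no exceptional vertices.
Choose a nonempty finite set $F \subset G$
such that $| g F \cap F | \geq \frac{3}{4} | F |$
for each of the finitely many elements $g$ which come from letters.
Let $m$ be $| F |$ times the number of sheets which meet~$\Omega$.
The rule will have radius $3 m + 1$.

A \emph{null cycle} is a cyclically nonbacktracking closed walk~$p$,
of length between $1$ and $2 m$, with $\gamma (p) = 1$.
Whether a walk is a null cycle depends only on its word.
Linearly order the words of null cycles.
An \emph{address} of~$v$ is a pair $(\omega, j)$
such that the $j$-th step of some null cycle with word~$\omega$
starts at~$v$.
Let $S$ be the set of vertices which have an address.
We distinguish three cases.

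Case~1: $v \in S$.
Take the lexicographically least address $(\omega, j)$ of~$v$,
and assign to $v$ the half edge by which that step leaves~$v$.
This half edge leads to a vertex of~$S$.
Suppose both halves of an edge are assigned,
at $v$ through $(\omega, j)$ and at $v'$ through $(\omega', j')$.
Then $v'$ has an address with word~$\omega$,
and $v$ has one with word~$\omega'$.
So $\omega = \omega'$.
The letters of $\omega$ in positions $j$ and $j'$
are reverses of each other.
Thus $j \neq j'$, say $j < j'$.
Now $(\omega, j + 1)$ is an address of~$v'$, so $j' = j + 1$.
This says that the null cycle backtracks, which is false.

Case~2: the distance from $v$ to $S$ is between $1$ and~$m$.
Assign to $v$ its first half edge which leads closer to~$S$.

Case~3: the distance from $v$ to $S$ exceeds~$m$.
Distinct walks $p$ and $p'$ from~$v$, of length at most~$m$,
cannot have both $\gamma (p) = \gamma (p')$ and the same terminal sheet.
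Otherwise they would have the same endpoint,
and cyclic reduction of $p$ followed by the reverse of $p'$
would give a null cycle within distance~$m$ of~$v$.
For $f \in F$, let $\Pi (v, f)$ be the set of walks from~$v$,
including the empty walk,
all of whose initial segments $p$ satisfy $\gamma (p) f \in F$.
At most $m$ of them have length at most~$m$.
Since $\Pi (v, f)$ is closed under taking initial segments,
all of its members have length less than~$m$.
We regard $\Pi (v, f)$ as a finite subtree of the universal cover.

Call a half edge at $v$ \emph{light for}~$f$
if fewer than half of the walks in $\Pi (v, f)$ begin with it.
For each~$f$, at most one of the three half edges is not light.
So some half edge is light for at least $\frac{2}{3} | F |$ elements~$f$.
Assign the first such half edge to~$v$.

Suppose both halves of an edge from $v$ to $v'$ are assigned in Case~3,
and let $g \in G$ be the element of this step.
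If $f \in F$ and $g f \in F$,
then $\Pi (v, f)$ and $\Pi (v', g f)$ are the same subtree,
and the edge cuts it into two parts.
So it cannot happen that the half at $v$ is light for~$f$
and the half at $v'$ is light for~$g f$.
If $s | F |$ is the number of such~$f$, we get
$2 \big( \frac{2}{3} - (1 - s) \big) \leq s$,
that is, $s \leq \frac{2}{3}$.
This contradicts the choice of~$F$.

Finally, a half edge assigned in Case~1 stays in~$S$,
and one assigned in Case~2 leads strictly closer to~$S$.
So no edge has both halves assigned if one of its ends is in Case~2,
or if its ends are in different cases.
\end{proof}

\begin{cor}\label{C_Pow}
If $A$ is compact, $B$ is open, and $3^r A \prec 2^r B$,
then $A \prec B + 2 T$.
\end{cor}

\begin{proof}
If $j \geq 1$ and $3^j A \prec 2^j B + 2 T$,
then Lemma~\ref{L_Three},
applied to $3^{j - 1} A$ and $2^{j - 1} B + T$,
gives $3^{j - 1} A \prec 2^{j - 1} B + 2 T$.
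Use this for $j = r, r - 1, \ldots, 1$.
\end{proof}

\begin{lem}\label{L_Two}
Let $A$ be compact, let $B$ be open, suppose that $2 A \prec 2 B$,
and let $k \geq 2$ be an integer.
Then $A \subset A' \cup A''$,
with $A'$ and $A''$ compact,
$k A' \prec 2 B$, and $A'' \prec B + T$.
\end{lem}

\begin{proof}
Use Construction~\ref{Cn_Gr} with $d = 2$.
We define a rule on the universal covers of the components,
which are paths.
It will be invariant under deck transformations.

A \emph{segment} is a directed subpath with $k$ vertices.
Each of its vertices has a \emph{forward} half edge,
the one which points in the direction of the segment.
The \emph{type} of the segment is the list, in order,
of the indices $c$ and the sides of these $k$ half edges.

Two segments with the same type and opposite directions are disjoint.
Otherwise there is $j$ such that
either their $j$-th vertices coincide or their $j$-th edges coincide.
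In the first case the $j$-th indices differ,
and in the second case the $j$-th sides differ.

Enumerate the $4^k$ types.
At stage~$i$, \emph{accept} every segment of the $i$-th type
which is disjoint from all segments accepted at earlier stages.
Accepted segments which meet have the same type,
and hence the same direction.
Every segment meets an accepted one.

If $v$ is a nonfinal vertex of an accepted segment,
assign to it the forward half edge.
If $v$ lies on no accepted segment,
assign to it its first half edge
which leads closer to the union of the accepted segments.
The two halves of an edge are never both assigned.
This is a rule of radius $(4^k + 3) k$.
Each exceptional vertex is the final vertex of one accepted segment,
and lies on no other.
Hence the segments belonging to distinct exceptional vertices
of the cover are disjoint.

Take $A'$ and $A''$ from Lemma~\ref{L_Glue}.
For $v \in A'$ and $j = 1, \ldots, k$,
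let $p_j (v) \in \Omega$
be the image of the $j$-th vertex of the segment of a lift of~$v$.
The map $(v, j) \mapsto p_j (v)$ is injective,
because a coincidence would lift to the universal cover.
On each piece of a finite relatively clopen partition of~$A'$,
the maps $p_j$ are moves.
So $k A' \prec \Omega$.
Also $\Omega \prec 2 B$, by means of $v \mapsto \theta (v, 1)$.
\end{proof}

\begin{prp}\label{P_Cmp}
Let $A \subset Y$ be closed and let $V \subset Y$ be open,
with $\mu (A) < \mu (V)$ for all $\mu \in M (Y)$.
Then $A \prec 10 (V + T)$.
\end{prp}

\begin{proof}
Put $U = V + T$.
We claim that if $D$ is compact and $2 D \prec 2 n U$,
then $D \prec (n + 4) U$.
Choose $r \geq 1$ with $2^r \geq 2 n$,
and apply Lemma~\ref{L_Two} with $B = n U$ and $k = 3^r$.
We get $D \subset D' \cup D''$
with $3^r D' \prec 2^r U$ and $D'' \prec n U + T$.
Corollary~\ref{C_Pow} gives $D' \prec U + 2 T$.
The claim follows.

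By Corollary~\ref{C_Mult}, there is $q$ with $q A \prec q V$.
If $2^j \geq q$,
then some multiple of $q$ lies between $2^j$ and $2^{j + 1}$.
So for large~$j$ we have
\[
2^j A \prec (2^{j + 1} + 8) U.
\]
By the claim,
this relation for $j \geq 1$ implies the same relation for $j - 1$.
The case $j = 0$ is the conclusion.
\end{proof}

\section{The radius of comparison}\label{Sec_Main}

We first show that for minimal actions
the second of Niu's conditions follows from the first.
The remainder of a castle lies in the factor generated by its bases,
so Proposition~\ref{P_Cmp} applies to it.

\begin{thm}\label{T_Cmp}
A minimal action of $G$ with the uniform Rokhlin property
has comparison.
\end{thm}

\begin{proof}
There are castles with arbitrarily large shapes and nonempty bases,
so $X$ is infinite.
Hence points have capacity zero and $X$ has no isolated points.

Let $A$ be closed and $B$ open,
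with $\mu (A) < \mu (B)$ for all $\mu \in M (X)$.
By semicontinuity and compactness,
the difference is bounded below by a positive constant.
So there is a closed set $D \subset B$ with nonempty interior
such that $B_0 = B \setminus D$ still satisfies $\mu (A) < \mu (B_0)$
for all~$\mu$.
Choose disjoint nonempty open sets $Q_0, Q_1 \subset D$.
By minimality,
there is a nonempty open set $V$
which has $20$ disjoint translates contained in~$Q_0$.
Also by minimality,
$\eta = \inf_{\mu} \mu (V)$ and $\inf_{\mu} \mu (Q_1)$ are positive.

By Lemma \ref{L_Usc}(\ref{L_Usc_2}),
every sufficiently invariant set $S$ satisfies
\begin{equation}\label{Eq_Vis}
\sum_{s \in S} 1_A (s x) \leq \sum_{s \in S} 1_{B_0} (s x)
\qquad \text{and} \qquad
10 \leq \sum_{s \in S} 1_{Q_1} (s x)
\end{equation}
for all $x \in X$.
Choose an open castle $(S_i, V_i)_{i = 1}^r$ with such shapes
whose remainder has capacity less than~$\eta$.
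By Lemma \ref{L_Usc}(\ref{L_Usc_1}),
there are continuous functions $\ph_i \colon X \to [0, 1]$,
with compact supports $C_i \subset V_i$, such that
\[
Z = X \setminus \bigcup_{i = 1}^r S_i \{ \ph_i > 0 \}
\]
has capacity less than~$\eta$.
Choose $\ph_0$ with $\{ \ph_0 > 0 \} = V$,
and put $\Phi = (\ph_0, \ldots, \ph_r)$.
The sets $Z$ and $V$ are preimages
of a closed set and an open set in~$X_{\Phi}$.
Proposition~\ref{P_Cmp} gives
\[
Z \prec 20 V + 10 \sum_{i = 1}^r \{ \ph_i > 0 \}.
\]

We have $20 V \prec Q_0$.
Use (\ref{Eq_Vis}) and Lemma~\ref{L_Count} over each base,
and then move the sets into the levels of the castle.
This gives
\[
10 C_i \prec Q_1 \cap S_i V_i
\qquad \text{and} \qquad
A \cap S_i C_i \prec B_0 \cap S_i V_i.
\]
All of the target sets are disjoint subsets of~$B$,
and $A \subset Z \cup \bigcup_i S_i C_i$.
So $A \prec B$.
\end{proof}

We collect the known results to be used.

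\begin{thm}\label{T_Known}
Let $G$ act freely and minimally on~$X$,
with the uniform Rokhlin property and comparison.
Then:
\begin{enumerate}
\item
$\rc (C^* (G, X)) \leq \frac{1}{2} \mdim (X, G)$ (Niu~\cite{Ni1}).
\item
$C^* (G, X)$ has stable rank one (Li and Niu~\cite{LN}).
\item
If $\mdim (X, G) = 0$,
then $C^* (G, X)$ is $\mathcal{Z}$-stable (Niu~\cite{Ni3}).
\item
If $m \in \N$ and $\mdim (X, G) < \frac{m}{2}$,
then $X$ embeds equivariantly in $([0, 1]^m)^G$ (Naryshkin~\cite{Na}).
\end{enumerate}
\end{thm}

The first three parts are proved in those papers
with Cuntz comparison of open sets in place of comparison.
That condition is implied by the following statement:
if $a, b \in C (X)_{+}$ and
$\mu (\{ a > 0 \}) < \mu (\{ b > 0 \})$ for all $\mu \in M (X)$,
then $a \precsim b$ in the crossed product.
Comparison gives this statement.
Indeed, for $\ep > 0$,
cover $\{ a \geq \ep \}$ by open sets $O_l$
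with disjoint translates $g_l O_l \subset \{ b > 0 \}$.
Choose $f_l \in C (X)_{+}$ which is nonzero exactly on~$O_l$.
Then
\[
(a - \ep)_{+} \precsim \sum_l f_l \precsim \bigoplus_l f_l
 \sim \sum_l f_l \circ g_l^{-1} \precsim b.
\]

\begin{proof}[Proof of the Main Theorem]
Let $N$ be the infinite normal subgroup in the hypothesis,
possibly $G$ itself.
By Lemma~\ref{L_Alm},
all elements of $N \setminus \{ 1 \}$ are thinly free.
By Proposition \ref{P_Nor}(\ref{P_Nor_2}),
so are all elements of $G \setminus \{ 1 \}$.
Theorem~\ref{T_URP} gives the uniform Rokhlin property,
and Theorem~\ref{T_Cmp} gives comparison.
Now apply Theorem~\ref{T_Known}.
\end{proof}

The first three conditions below place no restriction on the group,
and the last two place none on the action.

\begin{prp}\label{P_Ex}
Let $G$ act freely and minimally on~$X$.
Each of the following conditions implies
the hypothesis of the Main Theorem.
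\begin{enumerate}
\item\label{Ex_Mix}
Every ergodic measure in $M (X)$ is mixing.
\item\label{Ex_Tot}
Every infinite subgroup of $G$ acts minimally on~$X$.
\item\label{Ex_Dis}
$X$ has a free distal factor.
\item\label{Ex_Ct}
$G$ has an infinite normal subgroup
which has only countably many subgroups.
\item\label{Ex_FC}
Infinitely many elements of $G$ have finite conjugacy classes.
\end{enumerate}
\end{prp}

\begin{proof}
Let $\pi \colon X \to Y$ be an almost one-to-one factor,
and let $y_0$ have a one point fiber.
Then $y_0$ has trivial stabilizer,
so $Y$ is infinite and its invariant measures are nonatomic.

A nontrivial subgroup with only finitely many conjugates
fixes no point of~$Y$.
Otherwise, the points fixed by one of these conjugates
would form a nonempty closed invariant set not containing~$y_0$.
This settles~(\ref{Ex_FC}),
taking for $N$ the union of the finite conjugacy classes.

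Now let $N$ be a normal subgroup, let $\nu \in M (Y)$,
and suppose that the stabilizer of $y$ in~$N$
takes only countably many values on a set of full measure.
Its distribution is invariant under conjugation by~$G$,
so every value of positive probability has finitely many conjugates.
By the previous paragraph,
the stabilizer in~$N$ is trivial almost everywhere.
This settles~(\ref{Ex_Ct}).
It also shows, with $N = G$,
that for (\ref{Ex_Mix}) and~(\ref{Ex_Tot})
it is enough to prove that almost all stabilizers are finite.

Under~(\ref{Ex_Tot}), all stabilizers are finite,
since an infinite subgroup acts minimally on the infinite space~$Y$.
Under~(\ref{Ex_Mix}), an ergodic measure on $Y$
lifts to an ergodic measure on~$X$, and so is mixing.
Mixing actions on nonatomic probability spaces
have finite stabilizers almost everywhere~\cite{TD}.
The general case follows from the ergodic decomposition.

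Finally, assume~(\ref{Ex_Dis}),
and suppose that $\pi (k x) = \pi (x)$.
Choose $g_n \in G$ with $g_n \pi (x) \to y_0$.
Then $g_n x$ and $g_n k x$ both converge to the point over~$y_0$.
So $x$ and $k x$ are proximal,
and have the same image in the distal factor.
Since that factor is free, $k = 1$.
\end{proof}

The hypothesis of the Main Theorem is only one way
to verify the condition in Theorem~\ref{T_URP}.
For example, Proposition~\ref{P_Nor} verifies it
whenever $G$ has an infinite abelian normal subgroup,
whether or not there are allosteric factors.
What remains open is whether, in a free minimal action
of an arbitrary countably infinite amenable group,
every nontrivial element is thinly free.
By Theorem~\ref{T_URP},
this is equivalent to the uniform Rokhlin property for all such actions.
By Theorems \ref{T_Cmp} and~\ref{T_Known},
it would give the upper bound in the Phillips--Toms conjecture
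with no exception.

\begin{thebibliography}{EFF}

\bibitem[Ad]{Ad}
S.~Adams,
\emph{Trees and amenable equivalence relations},
Ergodic Theory Dynam.\ Systems \textbf{10} (1990), 1--14.

\bibitem[EN1]{EN1}
G.~A.\ Elliott and Z.~Niu,
\emph{The C*-algebra of a minimal homeomorphism of zero mean dimension},
Duke Math.~J. \textbf{166} (2017), 3569--3594.

\bibitem[EN2]{EN2}
G.~A.\ Elliott and Z.~Niu,
\emph{Mean dimension and radius of comparison},
arXiv:2610.11143.

\bibitem[EFF]{EFF}
P.~Erd\H{o}s, P.~Frankl, and Z.~F\"{u}redi,
\emph{Families of finite sets in which no set is covered
by the union of $r$ others},
Israel J.\ Math.\ \textbf{51} (1985), 79--89.

\bibitem[Ga]{Ga}
E.~Gardella,
\emph{Classifiability of crossed products},
arXiv:2610.06586.

\bibitem[GS]{GS}
M.~Ghaffari and H.-H.~Su,
\emph{Distributed degree splitting, edge coloring, and orientations},
Proceedings of the ACM--SIAM Symposium on Discrete Algorithms, 2017.

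\bibitem[GL]{GL}
E.~Glasner and C.~Liu,
\emph{Comparison and almost finiteness for actions of amenable groups},
arXiv:2609.23702.

\bibitem[Jo]{Jo}
M.~Joseph,
\emph{Amenable wreath products with non almost finite actions
of mean dimension zero},
Trans.\ Amer.\ Math.\ Soc.\ \textbf{377} (2024).

\bibitem[Ke]{Ke}
D.~Kerr,
\emph{Dimension, comparison, and almost finiteness},
J.~Eur.\ Math.\ Soc.\ \textbf{22} (2020), 3697--3745.

\bibitem[KS]{KS}
D.~Kerr and G.~Szab\'{o},
\emph{Almost finiteness and the small boundary property},
Comm.\ Math.\ Phys.\ \textbf{374} (2020), 1--31.

\bibitem[LN]{LN}
C.~G.\ Li and Z.~Niu,
\emph{Stable rank of $C (X) \rtimes \Gamma$},
arXiv:2008.03361.

\bibitem[Li]{Li}
N.~Linial,
\emph{Locality in distributed graph algorithms},
SIAM J.\ Comput.\ \textbf{21} (1992), 193--201.

\bibitem[Me]{Me}
T.~Meyerovitch,
\emph{A new notion of dimension for dynamical systems
and shift embeddability},
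arXiv:2601.13161.

\bibitem[Na]{Na}
P.~Naryshkin,
\emph{URP, comparison, mean dimension, and sharp shift embeddability},
arXiv:2410.01757.

\bibitem[Ni1]{Ni1}
Z.~Niu,
\emph{Comparison radius and mean topological dimension:
Rokhlin property, comparison of open sets,
and subhomogeneous C*-algebras},
J.~Anal.\ Math.\ \textbf{146} (2022), 595--672.

\bibitem[Ni2]{Ni2}
Z.~Niu,
\emph{Comparison radius and mean topological dimension:
$\Z^d$-actions},
arXiv:1906.09171.

\bibitem[Ni3]{Ni3}
Z.~Niu,
\emph{$\mathcal{Z}$-stability of transformation group C*-algebras},
Trans.\ Amer.\ Math.\ Soc.\ \textbf{374} (2021).

\bibitem[OA]{OA}
OpenAI,
\emph{Radius of comparison equals half the mean dimension},
preprint, September 2026.

\bibitem[OW]{OW}
D.~S.\ Ornstein and B.~Weiss,
\emph{Entropy and isomorphism theorems for actions of amenable groups},
J.~Anal.\ Math.\ \textbf{48} (1987), 1--141.

\bibitem[Ph1]{Ph1}
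N.~C.\ Phillips,
\emph{Large subalgebras},
preprint, 2014.

\bibitem[Ph2]{Ph2}
N.~C.\ Phillips,
\emph{The C*-algebra of a minimal homeomorphism with finite mean dimension
has finite radius of comparison},
arXiv:1605.07976.

\bibitem[TD]{TD}
R.~D.\ Tucker-Drob,
\emph{Mixing actions of countable groups are almost free},
Proc.\ Amer.\ Math.\ Soc.\ \textbf{143} (2015).

\end{thebibliography}

\end{document}
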